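# Absence of crystalline order in the BCS–BEC crossover

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theory of the BCS–BEC crossover takes for granted that the attractive Fermi gas remains uniform at strong coupling. We prove this for the full many-body problem with equal masses and equal chemical potentials in three dimensions. At temperature $T>0$, a modulation of the density or of the pair amplitude with mean square $I$ raises the grand potential per volume by an amount at least of order $Te^{-C/I}$. The constant is independent of the scattering length, the density and the range of the regularized contact interaction. This excludes crystals, supersolids, quasicrystals, amorphous solids and pair-density waves throughout the crossover. The same conclusion holds in the ground state, except possibly at densities strictly inside a first-order coexistence interval, should one exist.

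## 1. Introduction

A two-component Fermi gas is expected to evolve smoothly from Cooper pairs to a condensate of dimers as the attraction is increased. The usual argument, reviewed by Parish [1], is that a single uniform mean-field wave function describes both limits [2]. As Ref. [1] points out, this does not exclude that strong attraction instead makes the gas collapse or crystallize. The concern is real: dimers can crystallize at large mass ratio [3], and recent variational calculations find a crystal in the spin-imbalanced gas in two dimensions [4].

Collapse has now been excluded. Following work on the $N+1$ problem [5], Goto proved that the equal-mass zero-range gas is stable and has a thermodynamic limit [6]. These results do not determine its spatial structure. To our knowledge, uniformity has been established in the paired regime only within mean-field theory, for instance for the Hubbard model [7], or for the BCS functional under a spectral condition or near $T_c$ [8]. The general theorems that forbid crystals require two dimensions and $T>0$ [9].

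Here we exclude crystallization in three dimensions, with no mean-field approximation and no small parameter. We start from the fermionic Lee–Yang theorem of Rayudu, Misawa, Zhao and Takahashi [10], which forbids phase transitions in a nonzero pairing field. It leaves open which orders appear at zero field. We settle this for spatial order by combining it with a correlation inequality and with rotation invariance.

The physical idea is simple. Apply a weak potential shaped like the supposed crystal. The Lee–Yang property prevents the gas from jumping into that crystal, so the linear response must already be large. But an isotropic gas cannot respond so strongly on a whole sphere of wave vectors. This second step is in the spirit of Brazovskii's heuristic argument against continuous freezing [11].

## 2. The two-component Fermi gas

We set $\hbar=k_B=1$, $\beta=1/T$ and $\epsilon_k=k^2/2m$. For a real orbital $u$, let $c_\sigma(u)$ annihilate a fermion of spin $\sigma$ in $u$, and define

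$$P_u=c_\downarrow(u)c_\uparrow(u),\qquad N_u=\sum_\sigma c^\dagger_\sigma(u)c_\sigma(u).$$

We write $u_x=u(\cdot-x)$, and $d\Gamma(A)$ for the second quantization of a spin-independent one-body operator $A$. In a cube $D=[0,L]^3$ with hard walls, the Hamiltonian is

$$H-\mu N=d\Gamma\Big(-\frac{\nabla^2}{2m}-\mu\Big)+U\int dx\,P^\dagger_{g_x}P_{g_x},\qquad U\le0. \tag{1}$$

The form factor $g$ is any real, radial, square-integrable function with compact support and $\int g=1$. The integral runs over those $x$ for which $g_x$ is supported in $D$.

This is the contact Hamiltonian of Ref. [1], with the ultraviolet cut-off supplied by a factor $\hat g(k)$ on each field operator. The scattering length obeys

$$\frac{m}{4\pi a_S}=\frac1U+\int\frac{d^3k}{(2\pi)^3}\frac{\hat g(k)^4}{2\epsilon_k}. \tag{2}$$

The zero-range limit is taken by replacing $g$ with $r_0^{-3}g(x/r_0)$ and letting $r_0\to0$ at fixed $1/a_S$.

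A state $\omega$ is a density matrix of finite energy that commutes with fermion parity. It need not conserve particle number. Its grand potential is

$$\Omega(\omega)=\langle H-\mu N\rangle_\omega-TS(\omega),$$

where $S$ is the entropy. Let $p_L=-L^{-3}\min\Omega$.

We shall repeatedly use the following *tiling*. Place disjoint copies of $\omega$, arbitrarily translated and rotated, in a larger cube, and leave the remaining space empty. Kinetic energy, particle number and entropy are additive. The interaction inside each tile is unchanged because $g$ is radial, and all other interaction terms are nonpositive. Thus $n_t$ tiles have grand potential at most $n_t\Omega(\omega)$.

In particular, the pressure

$$p(\mu)=\lim_{L\to\infty}p_L=\sup_Lp_L$$

exists. It is finite, since the interaction has norm at most $|U|\|g\|_2^4L^3$, and it is convex in $\mu$. We say that $\omega$ has *excess at most* $\delta>0$ if

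$$\Omega(\omega)\le(-p+\delta)L^3. \tag{3}$$

An *equilibrium sequence* is a sequence of states at fixed $\mu$ and $T$ with $L\to\infty$ and $\delta\to0$. This includes Gibbs states, ground states, and the states selected by a vanishing symmetry-breaking field. The interaction may vary along the sequence.

## 3. The cost of a modulation

For a real normalized orbital, introduce the pseudospin operators

$$X_u=P_u+P_u^\dagger,\qquad Y_u=i(P_u-P_u^\dagger),\qquad Z_u=N_u-1.$$

They act as Pauli matrices when $u$ is empty or doubly occupied, and vanish otherwise.

A *probe* is a real normalized orbital $f$, supported in a ball of radius $\ell$ about the origin, that contains only angular momenta up to some finite $j$. Probes are dense among real normalized orbitals. Let $O_f$ be one of $N_f/2$, $X_f$ and $Y_f$. These measure the local density and the two components of the local pair amplitude.

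The profile of a state is $o(x)=\langle O_{f_x}\rangle_\omega$, which we set to zero within $\ell$ of the walls. Its Fourier coefficients are $o_q=L^{-3}\int_Do(x)e^{-iq\cdot x}dx$, with $q\in(2\pi/L)\mathbb Z^3$. For any fixed $q_0>0$, the *modulation intensity* is

$$I=\sum_q\big(1-e^{-q^2/q_0^2}\big)|o_q|^2\le1. \tag{4}$$

This is the elastic scattering intensity away from the forward direction. It detects any pattern on scales below $1/q_0$, whether periodic or not. Finally, define

$$\Theta(\eta)=p(\mu+\eta)+p(\mu-\eta)-2p(\mu)\ge0.$$

**Theorem.** *There is a constant $C$, depending only on $f$ and $q_0$, such that every state with excess at most $\delta$ satisfies*

$$I\le\frac{C}{\ln(1/\vartheta)}+\frac{12\ell}{L}. \tag{5}$$

*Here $\vartheta$ is either of the following numbers, provided it is less than one:*

$$\text{(a)}\ \ \vartheta=\frac{\delta\,\ell^3}{T}\quad(T>0),\qquad\qquad\text{(b)}\ \ \vartheta=\frac{[\delta+\Theta(\eta)]\,\ell^3}{\eta}\quad(T\ge0,\ \eta>0).$$

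Since $C$ does not depend on $U$, $g$ or $\mu$, the thermodynamic and zero-range limits can be taken together, at any relative rate.

**Corollary.** *At $T>0$, every equilibrium sequence has $I\to0$.*

*At $T=0$, let the pressures converge along the sequence to a finite function $p$, as is automatic for a fixed interaction. Then $I\to0$ if $p$ is differentiable at $\mu$, which holds for all but countably many $\mu$. At any remaining $\mu$, we still have $I\to0$ if the density $\langle N\rangle/L^3$ tends to either one-sided derivative $p'(\mu\pm)$.*

The proofs occupy Sections 4–6. Sections 7 and 8 deduce the corresponding statements for structure factors and for the ordinary particle density. From now on we set $\ell=1$.

## 4. The gas in a pairing field

The rotated copies $Rf$ of the probe span a real space of finite dimension $s$. Let $e_1,\dots,e_s$ be a real orthonormal basis of it. In a large cube $D'$ of volume $V'$, define

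$$\mathbf X=\int dx\sum_aX_{e_{a,x}},\qquad \mathbf Y=\int dx\sum_aY_{e_{a,x}},\qquad K=H-\mu N-h\mathbf X. \tag{6}$$

Here $h>0$, and integrals over probe positions cover the points at least unit distance from the walls. The sums over $a$ are independent of the basis, so we may always choose $e_1=Rf$. Also $\|\mathbf X\|\le sV'$.

In this section, brackets refer to the Gibbs state of $K$ at $T>0$. We write $A(\tau)=e^{\tau K}Ae^{-\tau K}$ and $\langle A;B\rangle=\langle AB\rangle-\langle A\rangle\langle B\rangle$.

### 4.1. Zeros of the partition function

Call an operator *admissible* if, up to a constant, it is a sum or norm-convergent integral of the following terms, with $u$ real and normalized:

1. $-\lambda\,d\Gamma(-\nabla^2/2m-\mu)$, with $\lambda\ge0$;
2. $JX_u^2$, with $J\ge0$;
3. $\alpha_1X_u+\alpha_2Y_u+\alpha_3Z_u$, with $\operatorname{Re}\alpha_1\ge|\operatorname{Im}\alpha_2|+|\operatorname{Im}\alpha_3|$.

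Since $P_u^\dagger P_u=(X_u^2+Z_u)/2$, the operator $-\beta K$ is admissible.

**Lemma 1.** *Let $A_1,\dots,A_n$ be admissible, with at least one $\lambda>0$. Let the coefficients $\alpha_i$ and the constants be affine functions of complex parameters in a connected open set. Then $\operatorname{Tr}(e^{A_1}\cdots e^{A_n})$ either has no zeros there or vanishes identically.*

This is a version of the theorem of Ref. [10]. We give a proof because we need complex transverse fields. The treatment of quadratic terms follows the idea of Ref. [10], and that of the interaction is of Lieb–Sokal type [12].

*Proof.* First take finitely many real orbitals, and let $\Psi=(c_\uparrow,c_\downarrow^\dagger)$ be the Nambu spinor. Then $X_u,Y_u,Z_u$ are $\Psi^\dagger(\sigma_{x,y,z}\otimes uu^T)\Psi$. Up to constants, terms 1 and 3 have the form $\Psi^\dagger M\Psi$ with

$$\sigma_xM+M^\dagger\sigma_x\ge0. \tag{7}$$

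For term 1 the left side vanishes. For term 3 it is $2(\operatorname{Re}\alpha_1-\operatorname{Im}\alpha_2\,\sigma_z+\operatorname{Im}\alpha_3\,\sigma_y)\otimes uu^T$.

Let $\Pi_i^+,\Pi_i^0,\Pi_i^-$ project onto the eigenvalues $1,0,-1$ of $X_{u_i}$, and put

$$B_i=\Pi_i^++\theta_i\zeta_i\Pi_i^0+\zeta_i^2\Pi_i^-.$$

We claim that

$$\operatorname{Tr}\prod_i\big(e^{\Psi^\dagger M_i\Psi}B_i\big)\ne0 \tag{8}$$

whenever every $M_i$ satisfies (7) strictly, $|\zeta_i|\le1$ and $0\le\theta_i\le1$.

Suppose first that all $\theta_i=1$ and $\zeta_i=e^{-z_i}\neq0$. Then $B_i=e^{-z_i}e^{z_iX_{u_i}}$ with $\operatorname{Re}z_i\ge0$. The trace is a nonzero multiple of $\det(1+\mathcal M)$, where $\mathcal M$ is a product of exponentials of matrices obeying (7), some of them strictly. Hence $\mathcal M^\dagger\sigma_x\mathcal M>\sigma_x$, and $\mathcal M$ cannot have the eigenvalue $-1$.

Next let some $\zeta_i$ tend to zero. By Hurwitz's theorem in the variables $M_i$, the limit has no zeros unless it vanishes identically. To exclude this, take all $M_i=t\sigma_x$ with $t\to\infty$. The trace is then dominated by the unique top eigenvector of $\Psi^\dagger\sigma_x\Psi$, on which every $B_i$ acts as the identity.

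Finally, lower the $\theta_i$ one at a time. At $\theta_i=1$, the trace as a function of $\zeta=\zeta_i$ has no zeros in the closed unit disc, so

$$F(\zeta)=F(0)(1-r_1\zeta)(1-r_2\zeta),\qquad |r_1|,|r_2|<1.$$

Thus $F(\zeta)/F(-\zeta)$ is a product of two numbers with positive real part, and does not lie in $(-\infty,0]$. The trace at general $\theta_i$ is $\frac12[(1+\theta_i)F(\zeta)+(1-\theta_i)F(-\zeta)]$, which is therefore nonzero. This proves (8).

For $\zeta_i=1$ and $\theta_i=e^{-J}$ we have $B_i=e^{-J}e^{JX_{u_i}^2}$. Every Trotter approximant of the trace in the lemma is thus, up to a nonzero factor, a limit of traces (8). Hurwitz's theorem gives the finite-dimensional result.

In the continuum, replace integrals by finite sums, and replace each orbital by its normalized projection onto finitely many real box modes. The other modes decouple and contribute a positive factor. The bounded terms converge in norm, so the traces converge locally uniformly by the Dyson expansion and Hölder's inequality. Hurwitz's theorem applies once more. ∎

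### 4.2. Density and pair correlations

**Lemma 2.** *For real normalized orbitals $u,u'$ and $0\le\tau\le\beta$,*

$$|\langle Z_u(\tau);Z_{u'}\rangle|\le\langle Y_u(\tau)Y_{u'}\rangle\le1. \tag{9}$$

*Proof.* Let $A=Y_u+i\sigma Z_u$ and $A'=Y_{u'}+i\sigma'Z_{u'}$, with $\sigma,\sigma'=\pm1$. Both operators square to zero. They are purely imaginary while $K$ is real, so

$$F(z,z')=\frac{\operatorname{Tr}\big(e^{-(\beta-\tau)K}e^{zA}e^{-\tau K}e^{z'A'}\big)}{\operatorname{Tr}e^{-\beta K}}=1+ibz+icz'+dzz'$$

with real $b,c,d$.

Conjugation by $e^{i\pi N/4}$ sends $Y$ to $X$ and $X$ to $-Y$. After this rotation, all four exponents are admissible when $\operatorname{Re}z,\operatorname{Re}z'>0$. By Lemma 1, $F$ has no zeros there.

If $d+bc$ were negative, then $z=1$, $z'=-(1+ib)/(d+ic)$ would be such a zero. Therefore

$$\langle A(\tau);A'\rangle=d+bc\ge0,$$

which is the Rayleigh inequality for stable polynomials [13]. Add these inequalities for $(\sigma,\sigma')$ and $(-\sigma,-\sigma')$. Since $\langle Y_u\rangle=0$ by reality, the result is

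$$\langle Y_u(\tau)Y_{u'}\rangle\ge\sigma\sigma'\langle Z_u(\tau);Z_{u'}\rangle.$$

This is the first inequality in (9). The second is Hölder's inequality for traces. ∎

Now define

$$\mathcal G(x,x',\tau)=\sum_{a,b}\langle Y_{e_{a,x}}(\tau)Y_{e_{b,x'}}\rangle.$$

Every term is nonnegative. Choosing $e_1=Rf$, we obtain for $O=Y$ or $O=N/2$, and for every rotation $R$,

$$\big|\langle O_{(Rf)_x}(\tau);O_{(Rf)_{x'}}\rangle\big|\le\mathcal G(x,x',\tau)\le s^2. \tag{10}$$

### 4.3. Sum rules

By gauge invariance, the partition function in a field $h\mathbf X+h'\mathbf Y$ depends only on $h^2+h'^2$. Differentiating twice at $h'=0$ gives

$$\int_0^\beta d\tau\iint dx\,dx'\,\mathcal G=\frac{\langle\mathbf X\rangle}{h}\le\frac{sV'}{h}. \tag{11}$$

For the ground state we also need to control the long-time part of this integral. For $0<t<\beta/2$,

$$\int_t^{\beta-t}d\tau\iint dx\,dx'\,\mathcal G\le\frac{1}{4h^2t^2}\frac{\partial\langle N\rangle}{\partial\mu}. \tag{12}$$

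To prove this, note that $[K,N]=2ih\mathbf Y$. Between eigenstates of $K$ with energy difference $E$, we therefore have $|\mathbf Y_{mn}|^2=E^2|N_{mn}|^2/4h^2$. A pair of levels with $E>0$, whose lower level has Gibbs weight $\rho_n$, contributes to the left side

$$2\rho_n|\mathbf Y_{mn}|^2\,\frac{e^{-tE}-e^{-(\beta-t)E}}{E}\le\frac{E^2e^{-tE}}{4h^2}\left[2\rho_n|N_{mn}|^2\,\frac{1-e^{-\beta E}}{E}\right].$$

The bracket is its contribution to $\partial\langle N\rangle/\partial\mu$. The remaining, zero-frequency part of that derivative is nonnegative. Since $E^2e^{-tE}\le t^{-2}$, Eq. (12) follows.

### 4.4. Nonlinear response

We shall apply a probe field $v$ much larger than $h$, so linear response is not enough. The next lemma bounds the full response. Its reflection step is due to Michelen and Sahasrabudhe; see also Eremenko and Fryntov [14].

**Lemma 3.** *Let $\mathbf O$ be bounded and Hermitian. Suppose that $\Xi(v)=\operatorname{Tr}e^{-\beta(K-v\mathbf O)}$ has no zeros for $|\operatorname{Im}v|<h$. Then $\Phi=T\ln\Xi$ satisfies, for $v\ge0$,*

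$$\Phi(v)\le\Phi(0)+v\Phi'(0)+\frac{h^2}{\pi^2}e^{\pi v/h}\,\Phi''(0). \tag{13}$$

*Proof.* The Trotter formula and Hölder's inequality give $|\Xi(x+iy)|\le\Xi(x)$. Fix $0<y_0<h$ and consider

$$F(v)=\Xi(v-2iy_0)/\Xi(v),\qquad0\le\operatorname{Im}v\le y_0.$$

Its modulus is at most one on the lower edge of this strip, and equals one on the upper edge.

It is also bounded inside. Indeed, $\ln\Xi(x)+\beta h\|\mathbf O\|-\ln|\Xi(v)|$ is nonnegative and harmonic in the disc $|v-x|<h$. Harnack's inequality then bounds $\Xi(x)/|\Xi(x+iy)|$ uniformly in real $x$ and $0\le y\le y_0$.

The Phragmén–Lindelöf principle now gives $|F|\le1$ in the strip. Taking the normal derivative at the upper edge yields $\partial_y\ln|\Xi(x+iy)|\le0$ at $y=y_0$. In other words, $\operatorname{Im}\Phi'\ge0$ for $0<\operatorname{Im}v<h$.

Write $\Phi'(v)=\psi(e^{\pi v/h})$. The function $\psi$ has nonnegative imaginary part in the upper half-plane, and is real and analytic on the positive axis. Its Nevanlinna representation gives

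$$\psi'(\zeta)=c+\int_{(-\infty,0]}\frac{d\nu(t)}{(\zeta-t)^2},\qquad c\ge0,\quad\nu\ge0.$$

This is nonincreasing for $\zeta>0$. Hence $\Phi''(v)\le e^{\pi v/h}\Phi''(0)$ for $v\ge0$, and two integrations give (13). ∎

## 5. Finite temperature

We now prove part (a). A gauge rotation of $\omega$ turns $X$ into $Y$ without changing $\Omega$, so it suffices to treat $O=Y$ and $O=N/2$. Below, $C$ denotes constants that depend only on $f$ and $q_0$.

Extend the profile $o$ periodically. Let $\varphi$ be the normalized Gaussian with Fourier transform $e^{-q^2/q_0^2}$, and define the template $w=(o-\varphi*o)/2$. It has zero mean, and

$$|w|\le1,\qquad\frac1{L^3}\int_Dw\,o=\frac I2,\qquad\sum_q|w_q|^2\le1,\qquad\sum_{q\neq0}\frac{|w_q|^2}{|q|}\le\frac1{4q_0}. \tag{14}$$

The last bound uses $(1-e^{-t^2})^2\le t$ for $t\ge0$.

For a rotation $R$ and a shift $y\in D$, we couple the gas in the large cube to

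$$\mathbf O=\int dx\;w(R^{-1}x-y)\,O_{(Rf)_x}. \tag{15}$$

With $e_1=Rf$ in (6), the operator $-\beta(K-v\mathbf O)$ is admissible for $|\operatorname{Im}v|<h$. Its partition function is positive for real $v$, so Lemmas 1 and 3 apply. We shall compare the resulting upper bound on $\Phi(v)$ with a variational lower bound.

### 5.1. Energy gained by the modulated state

Tile $D'$ with copies of $\omega$ in all the cubes $R(D+y+Ln)$, $n\in\mathbb Z^3$, that fit inside it. The uncovered volume is $o(V')$, uniformly in $R$ and $y$.

By (14), the interior of each tile contributes $L^3I/2$ to $\langle\mathbf O\rangle$. Its boundary layer contributes at least $-6L^2$. The variational principle therefore gives, for $v\ge0$,

$$\frac{\Phi(v)}{V'}\ge p-\delta-sh+v\Big(\frac I2-\frac6L\Big)-o(1) \tag{16}$$

as $V'\to\infty$ with everything else fixed.

### 5.2. Average over orientations

Let a bar denote the uniform average over $R$ and $y$. The Gibbs state of $K$ depends on neither, and $w$ has zero mean. Hence

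$$\Phi(0)/V'\le p+sh,\qquad\overline{\Phi'(0)}=0. \tag{17}$$

Averaging the second derivative over $y$ gives

$$\overline{\Phi''(0)}=\sum_q|w_q|^2\int_0^\beta d\tau\iint dx\,dx'\int dR\;e^{iRq\cdot(x-x')}F(R), \tag{18}$$

where $F(R)=\langle O_{(Rf)_x}(\tau);O_{(Rf)_{x'}}\rangle$.

The integral over $R$ decays with distance. To see this, note that $F$ is quartic in $Rf$, so it is a combination of Wigner functions of degree at most $4j$. By invariance of the Haar measure, we may put $q$ and $x-x'$ on the polar axis.

Averaging over the two azimuthal Euler angles then leaves a polynomial in $\cos\theta$ of degree at most $4j$. By (10) it is bounded by $\mathcal G$, and by Markov's polynomial inequality its derivative is bounded by $16j^2\mathcal G$. One integration by parts yields

$$\Big|\int dR\,e^{iRq\cdot(x-x')}F(R)\Big|\le\min\Big(1,\frac{1+16j^2}{|q|\,|x-x'|}\Big)\,\mathcal G(x,x',\tau). \tag{19}$$

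Split (18) at $|x-x'|=r$, and use (11) and (14) for the distant part. With $\chi=\overline{\Phi''(0)}/V'$, this gives

$$h\chi\le\frac Cr+\frac h{V'}\int_0^\beta d\tau\iint_{|x-x'|<r}dx\,dx'\,\mathcal G. \tag{20}$$

Since $\mathcal G\le s^2$, the last term is at most $Cr^3h/T$. Choose $h=\delta$, so that $h/T=\vartheta$, and $r=\vartheta^{-1/5}$. Then

$$h\chi\le C\vartheta^{1/5}. \tag{21}$$

Now take $v=(h/5\pi)\ln(1/\vartheta)$. The averaged last term of (13) is at most $ChV'$. Combining (13), (16) and (17), and letting $V'\to\infty$, we find

$$\frac h{5\pi}\ln\frac1\vartheta\;\Big(\frac I2-\frac6L\Big)\le\delta+2sh+Ch. \tag{22}$$

Division by $h=\delta$ proves part (a), and with it the Corollary for $T>0$.

## 6. Ground state

The estimate $Cr^3h/T$ fails as $T\to0$. We replace it using the sum rule (12), which controls slow pair fluctuations by the compressibility.

Keep $T>0$ for the moment and set $h=\delta+\Theta(\eta)$, so that $\vartheta=h/\eta$. Repeat Section 5 with a chemical potential $\mu'$ in the large cube. Include in the bar a uniform average over $|\mu'-\mu|\le\eta/2$.

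The trial grand potential is linear in $\mu'$, so (16) is unchanged after averaging. By convexity, $\overline{p(\mu')}\le p(\mu)+\Theta(\eta)/2$, which adds at most $h/2$ to (17).

Let $\Phi_0(\mu')$ denote $\Phi$ at $v=0$. It is convex, so

$$\overline{\frac{\partial\langle N\rangle}{\partial\mu'}}=\frac{\Phi_0'(\mu+\eta/2)-\Phi_0'(\mu-\eta/2)}{\eta}\le\frac{2}{\eta^2}\big[\Phi_0(\mu+\eta)+\Phi_0(\mu-\eta)-2\Phi_0(\mu)\big].$$

The pairing field changes $\Phi_0$ by at most $shV'$. Therefore

$$\limsup_{V'\to\infty}\frac1{V'}\overline{\frac{\partial\langle N\rangle}{\partial\mu'}}\le\frac{2[\Theta(\eta)+4sh]}{\eta^2}\le\frac{Ch}{\eta^2}. \tag{23}$$

In the last term of (20), use $\mathcal G\le s^2$ for times within $t$ of $0$ or $\beta$. Use (12) and (23) for the remaining times, if there are any. This gives

$$\limsup_{V'\to\infty}h\chi\le C\Big(\frac1r+r^3ht+\frac1{\eta^2t^2}\Big).$$

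The choices $r=\vartheta^{-1/5}$ and $t=\vartheta^{-1/5}/\eta$ reproduce (21). Equation (22) follows as before, and since $\delta\le h$, part (b) holds for $T>0$.

To reach $T=0$, note that $p_L$ is convex and nondecreasing in $T$. The same is true of $p=\sup_Lp_L$, so $p$ tends to its zero-temperature value as $T\to0$. Moreover, $\Omega(\omega)$ at $T>0$ is no larger than at $T=0$. We may thus apply (b) at small $T$, with excess $\delta+p|_T-p|_{T=0}$, and let $T\to0$. This completes the proof of the Theorem.

It remains to prove the Corollary at $T=0$. If $p$ is differentiable at $\mu$, then $\Theta(\eta)=o(\eta)$. Passing to the limit along the sequence and then letting $\eta\to0$ gives $I\to0$.

Suppose instead that the density tends to $p'(\mu+)$. We apply (b) at chemical potential $\mu+\eta$. Along the sequence, the excess there tends to

$$p(\mu+\eta)-p(\mu)-\eta\,p'(\mu+)=o(\eta).$$

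The second difference $p(\mu+2\eta)+p(\mu)-2p(\mu+\eta)$ is also $o(\eta)$, because the right derivative exists. Again $I\to0$. The case $p'(\mu-)$ is symmetric.

## 7. Bragg peaks and moving condensates

A state with a flat profile could still be a mixture of displaced crystals. Because the Theorem covers every state of small excess, it excludes this too.

Fix the interaction and a smooth probe. Assume that $T>0$, or that $T=0$ and $p$ is differentiable at $\mu$. Define the operators $O_q=L^{-3}\int dx\,e^{-iq\cdot x}O_{f_x}$ in $D$. Then every equilibrium sequence satisfies

$$\sup_{|q|\ge q_0}\langle O_q^\dagger O_q\rangle_\omega\to0. \tag{24}$$

Thus the structure factor has no Bragg peak. Since $P=(X-iY)/2$, no pair mode with $|q|\ge q_0$ is macroscopically occupied either. Any condensate seen by the probe has zero momentum.

To prove (24), let $A$ be the cosine or sine part of $O_q$, so that $\|A\|\le1$. By locality and the smoothness of $f$, the commutator $[H-\mu N,A]$ is bounded uniformly in $L$ and $q$.

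Perform the measurement with operators $M_\pm=\cos(\pi/4\mp A/2)$, for which $M_\pm^2=(1\pm\sin A)/2$. Its outcomes have probabilities $\pi_\pm\ge(1-\sin1)/2$ and states $\omega_\pm=M_\pm\omega M_\pm/\pi_\pm$.

The mean energy changes by $O(1)$. The mean entropy falls by at most $\ln2$, since the measurement channel is unital and has two outcomes. As neither state has $\Omega$ below $-pL^3$, both $\omega_\pm$ form equilibrium sequences. The Corollary gives $\langle A\rangle_{\omega_\pm}\to0$, and hence

$$(\sin1)\langle A^2\rangle_\omega\le\langle A\sin A\rangle_\omega=\pi_+\langle A\rangle_{\omega_+}-\pi_-\langle A\rangle_{\omega_-}\to0.$$

The wave vector may vary along the sequence, so (24) follows.

## 8. Zero-range limit and unitarity

So far we have measured the occupation of one orbital at a time. Let $\nu(x)$ be the mean total number of atoms within distance $\ell$ of $x$, again set to zero near the walls. We show that, under the conditions of the Corollary,

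$$\frac1{L^3}\int_D|\nu-\varphi*\nu|\,dx\to0\qquad\text{for every }\ell,q_0>0. \tag{25}$$

This holds both at fixed interaction and when $r_0\to0$ at fixed $1/a_S$. It says that the density, at any resolution, agrees with its average over arbitrarily long distances.

We need to know that no particles escape to infinite momentum as $r_0\to0$. For this we adapt Goto's stability proof [6], which rests on Lieb's spin-reflection positivity [15].

**Lemma 4.** *Let $\lambda_k$ be radial, bounded below by a positive constant, and of at most quadratic growth. If*

$$|U|\int\frac{d^3k}{(2\pi)^3}\frac{\hat g(k)^4}{2\lambda_k}\le1, \tag{26}$$

*then $d\Gamma(\lambda)+U\int dx\,P^\dagger_{g_x}P_{g_x}\ge0$.*

*Proof.* For a single pair, apply the Cauchy–Schwarz inequality at fixed total momentum, and use

$$\frac{\hat g(k)^2\hat g(k')^2}{\lambda_k+\lambda_{k'}}\le\frac{\hat g(k)^4}{4\lambda_k}+\frac{\hat g(k')^4}{4\lambda_{k'}}.$$

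For general states, it suffices to work with finitely many real orbitals and to add an arbitrarily small positive constant to $\lambda$. Represent a wave function as a matrix $W$ on the spinless Fock space. With $n_x=c^\dagger(g_x)c(g_x)$, the Hamiltonian acts as

$$\mathcal LW=d\Gamma(\lambda)W+Wd\Gamma(\lambda)-|U|\int dx\,n_xWn_x.$$

By the Trotter formula, $e^{-t\mathcal L}$ preserves positive matrices. The lowest eigenvalue $E$ therefore has an eigenvector $W\ge0$.

The one-pair block $\mathcal L_1$ is strictly positive, so $G=\int_0^\infty e^{-t\mathcal L_1}(1)\,dt$ is a positive definite matrix with $\mathcal L_1G=1$. Put $\Gamma=\bigoplus_n\bigwedge^nG$. The relation $\Gamma c^\dagger(u)=c^\dagger(Gu)\Gamma$ gives

$$\mathcal L\Gamma=\sum_ic_i^\dagger\Gamma c_i+|U|\int dx\,c^\dagger(g_x)c^\dagger(Gg_x)\,\Gamma\,c(Gg_x)c(g_x)\ge0.$$

Thus $E\operatorname{Tr}(W\Gamma)=\operatorname{Tr}(W\mathcal L\Gamma)\ge0$, and $E\ge0$. ∎

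In fixed units, take $b_k=1+|k|^{1/2}$ and $\lambda_k=\max(\epsilon_k-\mu-2b_k,\,E_*)$. By (2), condition (26) becomes

$$\int\frac{d^3k}{(2\pi)^3}\,\hat g(k)^4\Big(\frac1{2\lambda_k}-\frac1{2\epsilon_k}\Big)\le-\frac m{4\pi a_S}.$$

The bracket is integrable, and its integral tends to $-\infty$ as $E_*\to\infty$. By dominated convergence, one choice of $E_*$ works for all small $r_0$.

Lemma 4 then gives $H-\mu N-d\Gamma(b)\ge d\Gamma(\tilde b)$, where $\tilde b_k=\epsilon_k-\mu-\lambda_k-b_k$ equals $b_k$ at large $k$. The free-fermion variational principle, with Jensen's inequality for the restriction to $D$, yields

$$\Omega(\omega)-\langle d\Gamma(b)\rangle_\omega\ge-2L^3\int\frac{d^3k}{(2\pi)^3}\,T\ln\big(1+e^{-\tilde b_k/T}\big)\equiv-c_*L^3,$$

with the obvious limit at $T=0$. Since $p\ge0$, we obtain, uniformly in small $r_0$,

$$p\le c_*,\qquad\langle d\Gamma(b)\rangle_\omega\le(c_*+\delta)L^3. \tag{27}$$

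At fixed range, such bounds follow directly because the interaction has norm $O(L^3)$.

Now choose an orthonormal basis $f_1,f_2,\dots$ of probes in the ball of radius $\ell$, so that $\nu(x)=\sum_a\langle N_{f_{a,x}}\rangle_\omega$. Each term satisfies (25), by the Corollary and the Cauchy–Schwarz inequality.

The terms with $a>M$ are nonnegative, and their total integral is at most $\langle d\Gamma(t_M)\rangle_\omega$, where $t_M=\sum_{a>M}|\hat f_a|^2$. By Parseval's identity and Dini's theorem, $t_M$ is bounded and decreases to zero locally uniformly. Hence $\sup_kt_M(k)/b_k\to0$, and (27) makes the remainder uniformly small. This proves (25).

Equation (27) and convexity also ensure that the pressures converge along subsequences as $r_0\to0$. At unitarity and $T=0$, dimensional analysis gives $p=m^{3/2}\mu^{5/2}\mathcal F(m\mu r_0^2)$ for $\mu>0$. Provided the full limit $r_0\to0$ exists, which is what it means for the Bertsch parameter to be defined, the limiting pressure is proportional to $\mu^{5/2}$. There is then no exceptional chemical potential, and the unitary ground state is uniform at every positive density.

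## 9. Attractive Fermi Hubbard model

Lemmas 1–3 make no use of the continuum. They hold for the attractive Hubbard model with any real, spin-independent hopping. In particular, letting $h\to0$ in Lemma 2 gives, at every filling and temperature,

$$|\langle N_i;N_j\rangle|\le\langle P_i^\dagger P_j+P_iP_j^\dagger\rangle. \tag{28}$$

Pair correlations thus dominate density correlations site by site.

The step that fails on a lattice is the average over orientations. This failure is physical. At half filling on a bipartite lattice, pseudospin symmetry [16] turns (28) into an equality, and a checkerboard density wave is degenerate with the superfluid. The Lee–Yang property alone therefore does not decide between the two orders.

## 10. Concluding remarks

The uniformity assumed in the mean-field theory of the crossover is an exact property of the Hamiltonian (1). It holds on the BCS side, at resonance and on the BEC side, with bounds that survive the zero-range limit. Equal masses and equal chemical potentials enter through Eq. (7), in agreement with the crystals found when either condition is dropped [3,4].

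The result has definite limits. It concerns the contact interaction regularized as in (1), rather than arbitrary local potentials, and we have not proved convergence to the particular zero-range operator of Ref. [6]. It covers modulations of the density and the singlet pair amplitude, but not spin or current patterns. It does not establish superfluidity or exclude a transition between two uniform phases.

At $T=0$, the proof also leaves room for a modulated state at a density strictly between those of two coexisting uniform phases. Such a state could occur at only countably many values of $\mu$, and so could not occupy a region of the grand-canonical phase diagram.
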